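\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\newtheorem{ttt}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{coro}[lem]{Corollary}
\newtheorem{que}{Question}

\begin{document}
\title{Smooth stable ergodicity requires a dominated splitting outside a nowhere dense set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On any closed connected manifold of dimension at least three, we find a $C^1$ open and dense subset of the conservative diffeomorphisms without dominated splitting which contains no $C^r$ stably ergodic map, for any $2\le r\le\infty$. This answers a question of Tahzibi outside a nowhere dense set. In the same open set, $C^r$ generic maps have universal dynamics in the full dimension of the manifold, and KAM tori exist $C^\infty$ open and densely. The proof rests on a $C^r$ version of the mixing of eigenvalues of Bonatti, D\'{\i}az and Pujals, in which one homoclinic tangency replaces Franks' lemma.
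\end{abstract}

\section{Introduction}
Two problems guide the study of stable ergodicity:
\begin{enumerate}
\item Which forms of hyperbolicity make ergodicity survive perturbations?
\item How much hyperbolicity must be present when it does survive?
\end{enumerate}
This paper concerns the second one.

Let $M$ be a closed connected manifold of dimension $d\ge 3$ with a volume form $\omega$. For $r\in\{1,2,\dots,\infty\}$, let $\diff^r_\omega(M)$ be the space of $C^r$ diffeomorphisms with $f^*\omega=\omega$, with the $C^r$ topology. We call $f$ \emph{$C^r$ stably ergodic} if all maps in a neighborhood of $f$ in $\diff^r_\omega(M)$ are ergodic.

Anosov diffeomorphisms have this property for $r\ge2$, and so do many partially hyperbolic ones \cite{PS,ACW2}. Tahzibi \cite{Ta} proved it for diffeomorphisms with no hyperbolic subbundle at all. His examples still have a dominated splitting, and he asked whether $C^2$ stable ergodicity forces one \cite[Question 2]{Ta}.

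If ergodicity is required to survive $C^1$ small perturbations, the answer is yes \cite{BDP,AM}. The proof uses Franks' lemma to change the derivative at every point of a long periodic orbit, and such perturbations are not $C^2$ small. For surfaces and for symplectic maps there is a way around this difficulty. There the lack of domination yields, $C^1$ open and densely, a totally elliptic periodic point \cite{N,SX}, near which KAM theory applies. For volume preserving maps with $d\ge3$ this way is closed, since the periodic points of a generic map are all hyperbolic. Persistent invariant tori of codimension one do exist \cite{CS,X,Y}, but those theorems only concern maps which are locally close to integrable ones in a high topology.

Denote by $\cN\subset\diff^1_\omega(M)$ the closed set of diffeomorphisms with no dominated splitting.

\begin{ttt}\label{main}
There is an open subset $\cW$ of $\diff^1_\omega(M)$, contained and dense in $\cN$, with the following property. For $2\le r\le\infty$, every $f\in\cW\cap\diff^r_\omega(M)$ is a $C^r$ limit of conservative diffeomorphisms having a periodic ball whose orbit is not dense. In particular, a $C^r$ stably ergodic diffeomorphism has a dominated splitting, unless it lies in the closed nowhere dense set $\cN\setminus\cW$.
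\end{ttt}

Much more than ergodicity fails in $\cW$. Let $B$ be the closed unit ball of $\R^d$, and $\cE$ the set of $C^\infty$ embeddings $B\to\R^d$ with Jacobian $1$. The next notion comes from Bonatti--D\'{\i}az \cite{BD1} and Turaev \cite{Tu1}.

\begin{defi}
A \emph{renormalization} of $f$ is a map $\Psi^{-1}\circ f^N\circ\Psi:B\to\R^d$. Here $\Psi$ is a smooth embedding with constant Jacobian of an open set containing $B$, its image contains $f^N(\Psi B)$, and $f^i(\Psi B)\cap\Psi B=\emptyset$ for $0<i<N$. We call $f$ \emph{$C^r$ universal} if every element of $\cE$ is a $C^r$ limit of renormalizations of $f$.
\end{defi}

\begin{ttt}\label{universal}
For $2\le r\le\infty$, a $C^r$ generic element of $\cW\cap\diff^r_\omega(M)$ is $C^r$ universal.
\end{ttt}

\begin{coro}\label{kam}
In $\cW\cap\diff^\infty_\omega(M)$, with the $C^\infty$ topology:
\begin{enumerate}
\item every map in an open and dense subset has a set of positive volume filled by periodic tori of codimension one, and is not ergodic;
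\item the maps with positive metric entropy are dense.
\end{enumerate}
\end{coro}

Both theorems come from a criterion which involves no genericity. We order eigenvalues by decreasing modulus.

\begin{defi}\label{twisted}
A periodic saddle $p$ with unstable dimension $u$ is \emph{twisted} if:
\begin{enumerate}
\item its eigenvalues have distinct moduli;
\item for each $k\in\{1,\dots,d-1\}\setminus\{u\}$, it is homoclinically related to a saddle $q_k$ whose $k$-th and $(k+1)$-th eigenvalues are non-real conjugates, with a modulus shared by no other eigenvalue of $q_k$.
\end{enumerate}
\end{defi}

This is a $C^1$ open condition. It forbids domination at every index other than $u$, and non-real eigenvalues are used in the same way in \cite{Ta} to exclude partial hyperbolicity. A homoclinic tangency forbids the remaining index.

\begin{ttt}\label{criterion}
Let $2\le r\le\infty$. If $f\in\diff^r_\omega(M)$ has a twisted saddle with a homoclinic tangency, then $f$ is in the $C^r$ closure of $\cW\cap\diff^r_\omega(M)$. In particular it is not $C^r$ stably ergodic.
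\end{ttt}

Some comments on these results:
\begin{enumerate}
\item We do not settle Tahzibi's question for maps in $\cN\setminus\cW$. To apply Theorem \ref{criterion} to such a map, one would have to produce the saddles and the first tangency by a $C^r$ perturbation.
\item On surfaces, universality is generic in suitable Newhouse domains, by Gonchenko, Turaev and Shilnikov \cite{GTS} and Turaev \cite{Tu2}. In any dimension there are universal maps near the identity \cite{Tu2}. In higher dimension the unfolding of a generic tangency involves only the few leading eigenvalues \cite{GST}; for more degenerate tangencies see \cite{BR,MT}. Here all $d$ directions must become neutral at once. We know of no earlier open set with generic $C^r$ universality, $r\ge2$, in arbitrary dimension.
\item A dominated splitting gives positive metric entropy by Pesin's formula. So positive metric entropy is $C^\infty$ dense in a $C^1$ open and dense subset of $\diff^\infty_\omega(M)$. For surfaces, compare \cite{BT}.
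\end{enumerate}

The idea of the proof is the following. A homoclinic orbit of $p$ permutes the $d$ Lyapunov exponents of $p$ between its past and its future. We create many homoclinic orbits whose permutation is cyclic and join them by long passages near $p$. Along the resulting periodic orbit each direction experiences all the exponents, whose sum is zero. Permuting eigendirections is the idea of \cite{BDP}. What is new is that it is done with perturbations supported in finitely many balls, fixed before the lengths of the passages, so that the perturbations are $C^\infty$ small. The lengths are then used to select the nonlinear terms which survive rescaling. This gives arbitrary compositions of affine maps and quadratic shears, from which we conclude as in \cite{Tu1}.

Section \ref{prelim} fixes the notation. In Section \ref{example} we construct $\cW$. In Section \ref{proofs} we deduce the theorems from Proposition \ref{realize}, which is proved in Sections \ref{degenerate} and \ref{rescaling}. Appendix A treats non-conservative maps.

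\section{Preliminary}\label{prelim}
From now on $r\ge2$ is finite. All our perturbations of a $C^\infty$ map are $C^\infty$, so the case $r=\infty$ follows by taking $r$ large. We use a finite atlas in which $\omega$ is the standard volume. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\medskip\noindent{\bf Dominated splitting}:\\
This is a nontrivial invariant splitting $TM=E\oplus F$ such that, for some $n$ and all $x$, $\|Df^n|E_x\|\,\|(Df^n|F_x)^{-1}\|\le1/2$. We need the following known fact.

\begin{pro}\label{identity}
Every $f\in\cN$ is a $C^1$ limit of $C^\infty$ conservative diffeomorphisms with a periodic point at which the derivative of the return map is the identity.
\end{pro}

Indeed, $\cN$ is the closure of its interior \cite[Lemma 4.1]{ACW1}. For a $C^1$ generic conservative map, $M$ is a homoclinic class \cite{BC}. If a homoclinic class has no dominated splitting, a $C^1$ small conservative perturbation creates a periodic point with identity derivative \cite{BDP}. Finally one smooths the map \cite{Av} and restores the periodic point and its derivative by the next lemma.

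\medskip\noindent{\bf Local perturbations}:

\begin{lem}\label{local}
Let $U'\Subset U$ be balls in a chart. Any volume preserving affine map close to the identity, and any map $x\mapsto x+\ell(x-x_0)^2v$ with $x_0\in U$, $\ell$ linear, $\ell(v)=0$ and $|\ell|^2|v|$ small, agrees on $U'$ with a conservative diffeomorphism $h$ supported in $U$ and $C^\infty$ close to the identity.
\end{lem}
\begin{proof}
Such a map is the time one map of a small divergence free polynomial field $X$. Multiply a primitive of $\iota_X\omega$ by a fixed bump function.
\end{proof}

A \emph{perturbation near $z$} replaces $f$ by $h\circ f$, where $U$ is a small ball around $z$.

\medskip\noindent{\bf Passages}:\\
To lighten the notation we write as if the saddles were fixed points. For periodic saddles, the lengths $n$ below must be taken in suitable residue classes. This changes them by bounded amounts and affects none of the estimates.

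Let $q$ be a saddle, $y\in W^s(q)$ and $y'\in W^u(q)$. \emph{Passages from $y$ to $y'$} are orbit segments $x_0,\dots,x_n$, one for each large $n$, with $x_0\to y$ and $x_n\to y'$, which stay in a small neighborhood of $q$ except for a bounded number of steps at each end. They exist by the $\lambda$-lemma. They accumulate only on $q$, the forward orbit of $y$ and the backward orbit of $y'$. For some $C>0$ and $\theta<1$,
\begin{equation}\label{close}
\operatorname{dist}(x_t,q)\le C\theta^{\min(t,n-t)} .
\end{equation}

\medskip\noindent{\bf Key notion: the type of a homoclinic orbit}\\
Let $p$ be a saddle with Lyapunov exponents
$$\chi_1>\dots>\chi_u>0>\chi_{u+1}>\dots>\chi_d .$$
For $x\in W^u(p)$, the vectors whose backward growth rate is at most $-\chi_k$ form a subspace $F_k(x)$ of dimension $k$. For $x\in W^s(p)$, the vectors whose forward growth rate is at most $\chi_{k+1}$ form a subspace $E_k(x)$ of codimension $k$; we put $E_d=0$. The space $F_k(x)$ is the only $k$-plane whose backward iterates eventually stay in a narrow cone around the sum of the first $k$ eigenspaces of $p$, and $E_k(x)$ has the symmetric description. Both are continuous on compact pieces of the invariant manifolds. Note that $F_u=TW^u(p)$ and $E_u=TW^s(p)$.

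At a homoclinic point $z$ we have two full flags. By the Bruhat decomposition there are a basis $v_1,\dots,v_d$, which we call \emph{adapted}, and a unique permutation $w$ such that
$$F_k(z)=\spn\{v_i: i\le k\},\qquad E_k(z)=\spn\{v_i:w(i)>k\}.$$
We call $w$ the \emph{type} of the orbit of $z$. Thus $v_i$ has exponent $\chi_i$ in the past and $\chi_{w(i)}$ in the future. We have $F_k\cap E_k=0$ if and only if $w$ preserves $\{1,\dots,k\}$. Let $s_k$ be the transposition of $k$ and $k+1$.

\begin{lem}\label{exact}
If $F_k(z)\cap E_k(z)\neq0$, an arbitrarily small perturbation near $z$ gives the orbit of $z$ the type $s_k$.
\end{lem}
\begin{proof}
A perturbation $h$ fixing $z$ replaces the flag $F(z)$ by $Dh\,F(z)$ and leaves $E(z)$ unchanged. So we may replace $F$ by any nearby flag. Take $0\ne v\in F_k\cap E_k$. Moving $F_1,\dots,F_{k-1}$ inside $F_k$, we may assume that $F$ is generated by a basis whose $k$-th vector is $v$. Move $v$ inside $E_k$ so that $v\notin E_{k+1}$, and move the other basis vectors generically. Then $F_j\cap E_j\ne0$ exactly for $j=k$, so the type is $s_k$.
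\end{proof}

\section{An example for Theorem \ref{criterion}}\label{example}
We build a conservative blender-horseshoe with a fold, following Bonatti and D\'{\i}az \cite{BD2}, and add the saddles $q_k$. Here $u=2$.

Use coordinates $(x,c,y)\in\R\times\R\times\R^{d-2}$, and let $Q=[-2,2]^d$. Let $e$ be the first basis vector of $\R^{d-2}$, let $D$ be a diagonal matrix with distinct entries in $(0,1/10)$, and put $\Lambda=2/(3\det D)$. The affine maps
$$f_\pm(x,c,y)=\Big(\Lambda(x\mp1),\ \frac{3c\mp1}{2},\ Dy\pm e\Big)$$
preserve volume. On the disjoint boxes $V_\pm=Q\cap f_\pm^{-1}(Q)$ they define a horseshoe. Let $p$ be the fixed point of $f_-$. We prescribe more branches, all conservative, on disjoint domains inside $\{|x|<1/2\}$.
\begin{itemize}
\item For each $k\ne2$, take a tiny parallelogram $\Pi_k$ in the $(x,c)$-plane and a block diagonal affine map on $\Pi_k\times[-2,2]^{d-2}$. It sends $\Pi_k$ onto $[-2,2]^2$ and sends the $y$-cube into its interior, near the segment $(\frac32e,2e)$. We choose these images disjoint, and the eigenvalues as in Definition \ref{twisted}. The fixed point $q_k$ of this branch is homoclinically related to $p$.
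\item A small rectangle in $W^u_{loc}(p)$ is sent onto the folded surface
$$S_0=\{(x,-\tfrac32t^2,\tfrac12te):|x|\le2,\ |t|\le1\}.$$
We extend this map conservatively to a thin neighborhood of the rectangle.
\end{itemize}
The branches are orientation and volume preserving embeddings of disjoint balls with disjoint images. By isotopy extension and Moser's theorem, they extend to the time one map $f_0$ of a compactly supported conservative isotopy of $\R^d$.

\begin{lem}\label{robust}
For every $f$ which is $C^1$ close to $f_0$, the continuation of $p$ is twisted, and an arbitrarily $C^\infty$ small perturbation $h$ gives it a homoclinic tangency.
\end{lem}
\begin{proof}
The first assertion is clear. For $a\in\{-,+\}^{\mathbb N}$, let $W_a$ be the set of points with forward itinerary $a$ in the continuations of $V_\pm$. It is a $(d-2)$-disk, depending continuously on $a$ in the $C^1$ topology, and $|c|<1.1$ on it. The manifold $W^u(p)$ contains a surface $S$ which is $C^1$ close to $S_0$.

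Call \emph{horizontal} a curve in $Q$ which is a graph over $|x|\le3/2$ with slope at most $10^{-3}$. Suppose that such a curve has a point with $|c|\le0.6$. Its image under the branch given by the sign of $c$ contains another horizontal curve with this property. By induction, the curve meets some $W_a$.

In particular $S$ meets some $W_a$. By compactness there is a lexicographically largest such $a$. Take $z\in S\cap W_a$. It is interior to $S$, since on $\partial S$ either $|x|$ is near $2$ or $c$ is near $-3/2$. We claim that $S$ is not transverse to $W_a$ at $z$.

Suppose it is. By the $\lambda$-lemma, for large $n$ the $n$-th image of a neighborhood of $z$ in $S$ contains a disk close to a full local unstable leaf of the horseshoe. So the itinerary $a_0\dots a_{n-1}{+}{+}{+}\dots$ occurs on $S$. By maximality, $a$ ends with infinitely many signs $+$. It is not constant, because $c$ is near $1$ on $W_{+++\dots}$. Thus
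$$a=a_0\dots a_{j-1}{-}{+}{+}{+}\dots$$
Then $f^j(z)$ has $c$ near $1/3$. It lies on a horizontal curve in $f^j(S)$ whose points have followed $a_0\dots a_{j-1}$. The image of this curve under the branch $+$ contains a horizontal curve with $c$ near $0$. Hence an itinerary beginning with $a_0\dots a_{j-1}+$ occurs on $S$. This contradicts maximality and proves the claim.

The disk $W_a$ is a $C^1$ limit of disks $W_{a'}\subset W^s(p)$. The backward iterates of $z$ and the forward iterates of $W_{a'}$ have $y$ near $\pm e$, so they avoid a fixed ball around $z$. A small perturbation in that ball makes $S$ tangent to some $W_{a'}$.
\end{proof}

Rescale so that the isotopy is supported in the interior of $B$, and let $\cU$ be the open $C^1$ neighborhood of $f_0|B$ given by the lemma. Define
$$\cW=\{f\in\diff^1_\omega(M):\ f\text{ has a renormalization in }\cU\}.$$
This set is open. By Lemma \ref{robust}, the hypothesis of Theorem \ref{criterion} holds on a $C^r$ dense subset of $\cW\cap\diff^r_\omega(M)$.

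\begin{lem}\label{dense}
The closure of $\cW$ contains $\cN$.
\end{lem}
\begin{proof}
We argue as in \cite{BD1}. For large $m$, the isotopy gives $f_0=\varphi_m\circ\dots\circ\varphi_1$ with each $\varphi_i$ close to the identity. Let $T$ rotate the first two coordinates of $\xi\in B$ by the angle $2\pi\beta(|\xi|)/m$, where $\beta=1$ on $[0,1/2]$ and $\beta=0$ near $1$. Choose a small ball in $\frac12B$ with $m$ disjoint iterates. Compose $T$ with copies of $\varphi_1,\dots,\varphi_m$, carried to these iterates by similarities compatible with $T$. We get a conservative map $\psi$, supported in $B$ and $C^1$ close to the identity, which has $f_0$ as a renormalization.

Now let $g$ be given by Proposition \ref{identity}. Compose $g$ with a copy of $\psi$ in the ball of radius $\rho$ around the periodic point. This is $C^1$ small, uniformly in $\rho$. As $\rho\to0$, the rescaled return map converges to $\psi$ in the $C^1$ topology. So the new map belongs to $\cW$ for small $\rho$.
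\end{proof}

\section{Shears and the proof of the theorems}\label{proofs}
A \emph{shear field} of degree $k$ on $\R^d$ is a nonzero field $X=\ell(\xi)^kv$ with $\ell$ linear and $\ell(v)=0$. Its time one map $\xi\mapsto\xi+X(\xi)$ is a \emph{shear}. Put $\sigma(\xi)=\xi+\xi_2^2e_1$. An \emph{elementary map} adds to one coordinate an affine function of the others.

A \emph{word} is a finite composition of \emph{letters}, each of which is $\sigma$ or an elementary map. In a \emph{family of words}, the coefficients of the elementary letters depend continuously on a parameter in a compact set.

Elementary maps generate the affine maps of determinant one. Writing $E_{ij}(t)$ for the map which adds $t\xi_j$ to $\xi_i$, we have
\begin{equation}\label{diag}
\operatorname{diag}(t,t^{-1})=E_{12}(t)E_{21}(-t^{-1})E_{12}(t)E_{12}(-1)E_{21}(1)E_{12}(-1).
\end{equation}
So a diagonal matrix of determinant one is a product of $6(d-1)$ linear elementary maps. Since $d\ge3$, any two shears of the same degree are conjugate in $SL(d,\R)$. In particular $\sigma^{-1}$ is a word, and the words form a group.

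The next lemma combines arguments of Derksen (see \cite{vdE}) and Anders\'en \cite{An}.

\begin{lem}\label{shears}
\begin{enumerate}
\item Every shear of degree $k\ge1$ is a word whose letters fix the origin.
\item The shear fields of degree $k$ span the divergence free homogeneous polynomial fields of degree $k$.
\item Every element of $\cE$ is a $C^r$ limit of words.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Assume the statement for degree $k$. A commutator of $\sigma$ with $\xi\mapsto\xi+\xi_3^ke_2$ adds $2\xi_2\xi_3^k+\xi_3^{2k}$ to $\xi_1$. A commutator of this map with $E_{23}(1)$ adds $2\xi_3^{k+1}$ to $\xi_1$.

(2) By the Poincar\'e lemma, these fields are spanned by the fields $(\partial_jH)e_i-(\partial_iH)e_j$ with $H$ homogeneous of degree $k+1$. Such an $H$ is a linear combination of powers of linear forms, and a power gives a shear field or zero.

(3) Let $\Phi\in\cE$. Composing with an affine map, we may assume $\Phi(0)=0$ and $D\Phi(0)=\id$. The path $\Phi(t\xi)/t$ joins the identity to $\Phi$ in $\cE$. It is generated by a time dependent divergence free field, defined on embedded balls. Approximating a primitive by polynomials, we may replace this field by one which is polynomial, divergence free and piecewise constant in time. By (2) and the Lie--Trotter product formula, its time one map is a $C^r$ limit on $B$ of compositions of shears.
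\end{proof}

Here is our main technical result.

\begin{pro}\label{realize}
Let $f\in\diff^r_\omega(M)$ have a twisted saddle with a homoclinic tangency. Let $\cV$ be a $C^r$ neighborhood of $f$ and $\Phi_\lambda$ a family of words. Then there are maps $g_{n,\lambda}\in\cV$ with renormalizations $R_{n,\lambda}$, continuous in $\lambda$ for the $C^r$ topology, such that $R_{n,\lambda}\to\Phi_\lambda$ in $C^r(B)$ uniformly in $\lambda$. If all the letters fix the origin, so does $R_{n,\lambda}$.
\end{pro}

\begin{coro}\label{jet}
Under the same hypotheses, some $g\in\cV$ has a periodic point at which the return map has the $r$-jet of the identity.
\end{coro}
\begin{proof}
Let $J$ be the Lie group of $r$-jets fixing $0$ whose Jacobian equals $1$ up to order $r-1$. Its Lie algebra consists of the divergence free polynomial fields with terms of degrees $1,\dots,r$. It has a basis of shear fields $X_1,\dots,X_N$. Put
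$$\Phi_\lambda=\exp(\lambda_1X_1)\circ\dots\circ\exp(\lambda_NX_N),\qquad |\lambda|\text{ small}.$$
We have $\exp(tX_i)=\exp((1+t)X_i)\circ\exp(-X_i)$. The first factor is conjugate to $\exp X_i$ by a matrix which equals $\operatorname{diag}(1+t,(1+t)^{-1},1,\dots,1)$ in a fixed basis. By (\ref{diag}) and Lemma \ref{shears}, $\Phi_\lambda$ is a family of words whose letters fix the origin.

The map sending $\lambda$ to the jet of $\Phi_\lambda$ is a local homeomorphism onto a neighborhood of the identity of $J$. The jets of $R_{n,\lambda}$ define continuous maps into $J$ converging uniformly to it. By Brouwer's theorem, for large $n$ one of these jets is the identity.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{main}.}
Let $f\in\cW\cap\diff^r_\omega(M)$. By Lemma \ref{robust} and Corollary \ref{jet}, after a $C^r$ small perturbation there is a periodic point whose return map $R$, read in a chart centered at that point, has the $r$-jet of the identity. Then $R_\rho(x)=R(\rho x)/\rho$ satisfies
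$$\|R_\rho-\id\|_{C^r(2B)}=o(\rho^{r-1})\qquad(\rho\to0).$$

Use the coordinates $\vartheta\in S^{d-1}$ and $I=(|x|^d-1)/d$, in which the volume is $d\vartheta\,dI$. The image of the unit sphere under $R_\rho$ is a graph $I=a(\vartheta)$ with $\|a\|_{C^r}=o(\rho^{r-1})$. Since $R_\rho$ preserves volume, $a$ has zero mean. The field $b=\nabla\Delta^{-1}a$ on the sphere has divergence $a$, and $\|b\|_{C^r}\le C\|a\|_{C^r}$ by the Schauder estimates. Let $\beta$ be a bump function with small support, equal to $1$ near $0$. The field
$$-\beta(I)\,a(\vartheta)\,\partial_I+\beta'(I)\,b(\vartheta)$$
is divergence free, and its time one map $H$ takes the graph back to the sphere. Moreover $x\mapsto\rho H(x/\rho)$ tends to the identity in the $C^r$ topology. Composing with this map makes the ball of radius $\rho$ periodic. For small $\rho$ its orbit is not dense, so the new map is not ergodic.

The same argument and \cite{Av} show that every element of $\cW$ is a $C^1$ limit of maps having a periodic point with identity derivative. Since $\cN$ is closed, $\cW\subset\cN$. Density is Lemma \ref{dense}. \qed

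\medskip\noindent{\bf Proof of Theorems \ref{universal} and \ref{criterion}.}
Fix $\Phi\in\cE$ and $\varepsilon>0$. Having a renormalization at $C^r$ distance less than $\varepsilon$ from $\Phi$ is an open condition. By Lemma \ref{shears} and Proposition \ref{realize}, it holds arbitrarily near any map satisfying the hypothesis of Theorem \ref{criterion}. Taking $\Phi=f_0|B$ and using Theorem \ref{main} proves Theorem \ref{criterion}. By Lemma \ref{robust} the condition is also dense in $\cW\cap\diff^r_\omega(M)$. Since $\cE$ is separable, Baire's theorem gives Theorem \ref{universal}. \qed

\medskip\noindent{\bf Proof of Corollary \ref{kam}.}
By the volume preserving KAM theorem of Herman \cite{Y} (see also \cite{CS,X}), there is a nonempty $C^\infty$ open subset of $\cE$ whose elements have a set of positive volume filled by invariant tori of codimension one. By Theorem \ref{universal}, having a renormalization in this set is an open and dense condition. Each torus bounds an invariant domain, which proves (1).

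For (2), take $R$ as in the proof of Theorem \ref{main}, now of class $C^\infty$. The path $R(tx)/t$ is generated by divergence free fields of order $O(|x|^{r+1})$, with primitives of order $O(|x|^{r+2})$. Cut off the primitives at a small radius. This gives a conservative map, $C^r$ close to the identity and equal to $R$ near $0$. After composing with its inverse, the return map is the identity on a ball. This ball supports a smooth conservative flow with positive metric entropy: suspend Katok's map of the disk \cite{K} inside an embedded $S^1\times D^2\times D^{d-3}$. Compose with the time $t$ map of this flow, for small $t>0$. \qed

\section{Degenerate homoclinic orbits}\label{degenerate}
In this section we create homoclinic orbits of cyclic type. We do not use that $f$ preserves volume, although all the perturbations $h$ do.

\subsection{Passages near a focus}
Let $\mathsf R_\alpha$ denote the rotation of $\R^2$ by the angle $\alpha$.

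\begin{lem}\label{focus}
Let $A$ be an invertible real matrix whose eigenvalues of largest modulus are two simple non-real eigenvalues $\rho e^{\pm i\alpha}$. Let $A^n_0,\dots,A^n_{n-1}$ satisfy $\|A^n_t-A\|\le C\theta^{\min(t,n-t)}$. Suppose that for each fixed $t$ the matrices $A^n_t$ and $A^n_{n-1-t}$ converge to invertible matrices $A_t$ and $A'_t$. Then
$$\rho^{-n}A^n_{n-1}\cdots A^n_0=L'\,\mathsf R_{n\alpha}\,L+o(1).$$
Here $L$ is a surjection onto $\R^2$ depending continuously on $(A_t)$, and $L'$ is an injection of $\R^2$ depending continuously on $(A'_t)$.
\end{lem}
\begin{proof}
We may assume $\rho=1$ and choose a norm with $\|A\|=1$. Then $A^n=\iota\mathsf R_{n\alpha}\pi+o(1)$, where $\iota$ and $\pi$ are the inclusion of the leading eigenplane and the projection onto it. The errors $A_t^n-A$ are summable. So all the products are bounded, and the product over $T\le t<n-T$ equals $A^{n-2T}+O(\theta^T)$. For the same reason the limits
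$$L=\lim_{T\to\infty}\mathsf R_{-T\alpha}\pi A_{T-1}\cdots A_0,\qquad L'=\lim_{T\to\infty}A'_0\cdots A'_{T-1}\iota\mathsf R_{-T\alpha}$$
exist, with errors $O(\theta^T)$. This gives the formula and the continuity. Finally $L=(\mathsf R_{-T\alpha}\pi+O(\theta^T))A_{T-1}\cdots A_0$, so $L$ has rank two. The same holds for $L'$.
\end{proof}

The next proof uses the rotation at a focus in two ways. The first goes back to \cite{BDP,BV}. The second is a familiar mechanism for secondary tangencies at a saddle-focus.

\begin{pro}\label{flips}
Let $f$ have a twisted saddle $p$ with a homoclinic tangency, and let $k_1,\dots,k_m\in\{1,\dots,d-1\}$. After an arbitrarily $C^r$ small perturbation, $p$ has $m$ distinct homoclinic orbits of types $s_{k_1},\dots,s_{k_m}$, and no nonzero integer combination of $\chi_1,\dots,\chi_d$ vanishes except possibly the multiples of their sum.
\end{pro}
\begin{proof}
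The statement is symmetric under replacing $f$ by $f^{-1}$. Since $d\ge3$, we may therefore assume $u\le d-2$, so that $q_{u+1}$ is defined.

\emph{Preparation.} By the $\lambda$-lemma, a disk of $W^u(q_{u+1})$ is as $C^1$ close as we wish to $W^u(p)$ near the tangency point. Perturb very slightly near the saddles, so that the exponents of $p$ are as stated and the arguments of the distinguished eigenvalues of the $q_k$ are irrational multiples of $\pi$. Then perturb near the tangency point to obtain a point $z$ where $W^u(q_{u+1})$ is tangent to $W^s(p)$.

We now add the homoclinic orbits one at a time. Each perturbation is supported away from the saddles and from the homoclinic orbits already built, and preserves the tangency at $z$. By Lemma \ref{exact}, it suffices to produce a new homoclinic orbit with $F_k\cap E_k\ne0$.

\emph{The case $k\ne u$.} Let $q=q_k$, and take transverse intersections
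$$y\in W^u(p)\cap W^s(q),\qquad y'\in W^u(q)\cap W^s(p).$$
By the $\lambda$-lemma there are passages from $y$ to $y'$ with $x_0$ and $x_n$ in fixed disks of $W^u(p)$ and $W^s(p)$. By (\ref{close}), Lemma \ref{focus} applies to the exterior powers $\wedge^kDf(x_t)$.

Let $v$ be a $k$-vector representing $F_k(y)$, and $\eta$ a $k$-form with kernel $E_k(y')$. A $k$-plane meets $E_k(y')$ nontrivially if and only if $\eta$ vanishes on it. A nonempty open set of decomposable $k$-vectors spans the whole exterior power, and the same is true of forms. Hence, after a perturbation near $y'$ fixing $y'$, we have $\eta L'\neq0$. For the same reason there are $T_\pm\in SL(d,\R)$, arbitrarily close to the identity, such that the two vectors $L(\wedge^kT_\pm)v$ are independent. Since $\alpha/\pi$ is irrational, for infinitely many $n$ the numbers
$$\eta L'\,\mathsf R_{n\alpha}\,L(\wedge^kT_\pm)v$$
have opposite signs and are bounded away from zero.

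Fix such an $n$, large. By Lemma \ref{focus} and the intermediate value theorem, some $T$ on a short path from $T_-$ to $T_+$ satisfies
$$Df^n\big(TF_k(x_0)\big)\cap E_k(x_n)\ne0 .$$
Perturb in a ball around $y$, chosen independently of $n$, by a map fixing $x_0$ with derivative $T$. The orbit of $x_0$ meets this ball only once, so it is the required homoclinic orbit.

\emph{The case $k=u$.} Let $q=q_{u+1}$. Its leading stable eigenvalues are $\rho e^{\pm i\alpha}$. Take $C^2$ coordinates $(x,s)\in\R^u\times\R^{d-u}$ near $q$ with $W^u_{loc}(q)=\{s=0\}$ and $W^s_{loc}(q)=\{x=0\}$. The second component of $f$ has the form $A(x,s)s$, where the matrix $A(x,s)$ is of class $C^1$.

Replacing points by iterates, we may assume that $z=(x_*,0)$, and that a disk $D\subset W^u(p)$ crosses $W^s_{loc}(q)$ transversally at a point $y$. A continuous family of small perturbations, near an earlier point of the orbit of $y$ outside this chart, moves $D$ to disks $D_\lambda$. Their crossing points $y_\lambda$ can be made to follow any short path near $y$.

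Near $z$, the set $f^n(D_\lambda)$ contains the graph of a function $s_{n,\lambda}(x)$, which tends to $0$ in the $C^1$ topology. Lemma \ref{focus}, applied to the matrices $A(x,s)$ along passages, gives
\begin{equation}\label{spiral}
s_{n,\lambda}(x)=\rho^n\big(L'(x)\,\mathsf R_{n\alpha}\,\zeta(y_\lambda)+o(1)\big)
\end{equation}
uniformly in $x$ and $\lambda$. Here $L'(x)$ is injective and continuous in $x$, and
$$\zeta=\lim_{T\to\infty}\rho^{-T}\mathsf R_{-T\alpha}\,\pi\circ f^T|W^s_{loc}(q).$$
By the proof of Lemma \ref{focus}, the derivatives in this limit converge uniformly to surjections. So $\zeta$ is a submersion. We choose the path so that the values of $\zeta$ at its two ends are independent.

Perturb near a later point of the orbit of $z$, keeping the tangency, to arrange the following. The tangent spaces of $W^u(q)$ and $W^s(p)$ at $z$ meet in a line. The hyperplane $H$ which they span does not contain the image of $L'(x_*)$. The contact is quadratic; a quadratic shear from Lemma \ref{local} achieves this.

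Write $W^s(p)$ near $z$ as the zero set of a $C^2$ submersion $(X,Y)$ with values in $\R^{u-1}\times\R$ and $\ker dY(z)=H$. On $W^u(q)$, the equation $X=0$ defines a curve on which $Y$ has a nondegenerate critical point at $z$. Replace $Y$ by $\pm Y+K|X|^2$ with $K$ large. Then $Y(x,0)\asymp|x-x_*|^2$ near $x_*$.

Let $\mu_n(\lambda)$ be the minimum of $Y$ on the curve $\{X=0\}$ in the graph of $s_{n,\lambda}$, within a fixed small neighborhood of $z$. This curve has a point with $|x-x_*|=O(\rho^n)$. So $\mu_n\le O(\rho^n)$, and at a minimum point $x\to x_*$. At both of these points,
$$Y(x,s_{n,\lambda}(x))=Y(x,0)+\partial_sY(z)\,s_{n,\lambda}(x)+o(\rho^n).$$
At the first $Y(x,0)=O(\rho^{2n})$, and at the second $Y(x,0)\ge0$. With (\ref{spiral}) we get
$$\rho^{-n}\mu_n(\lambda)=\partial_sY(z)L'(x_*)\,\mathsf R_{n\alpha}\,\zeta(y_\lambda)+o(1).$$
The linear form $\partial_sY(z)L'(x_*)$ is nonzero. As before, for a suitable large $n$ the continuous function $\mu_n$ changes sign along the path, so it vanishes for some $\lambda$. At the minimum point the curve then meets $W^s(p)$ and is tangent to it. This is a new homoclinic orbit with $F_u\cap E_u\neq0$.
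\end{proof}

\subsection{Passages near $p$}
\begin{lem}\label{lines}
Consider passages from $y\in W^s(p)$ to $y'\in W^u(p)$. Let $(e_i)$ and $(e'_i)$ be bases at $y$ and $y'$ such that, for all $k$,
$$E_k(y)=\spn\{e_i:i>k\},\qquad F_k(y')=\spn\{e'_i:i\le k\}.$$
Then there are bases $(e^n_i)$ at $x_0$ such that:
\begin{enumerate}
\item $e_i^n\to e_i$, and the line of $Df^ne^n_i$ tends to the line of $e'_i$;
\item $|Df^te^n_i|\asymp e^{t\chi_i}$, uniformly in $n$ and $0\le t\le n$;
\item the bases obtained by normalizing $(Df^te^n_i)_i$ stay in a compact set of bases.
\end{enumerate}
\end{lem}
\begin{proof}
Using charts, regard $G_k=\spn\{e_i:i\le k\}$ as a subspace at $x_0$, and $H_k=\spn\{e'_i:i\ge k\}$ as a subspace at $x_n$.

Since $G_k$ is transverse to $E_k(y)$, its iterates enter, in bounded time, a narrow cone around the sum of the first $k$ eigenspaces of $p$. There the action on the Grassmannian is a contraction. By (\ref{close}), the distance from $Df^tG_k$ to that sum is $O(\theta^{\min(t,n-t)})$, after increasing $\theta<1$. By the cone description of $F_k$, we also have $Df^nG_k\to F_k(y')$.

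Symmetrically, $Df^{t-n}H_k$ is $O(\theta^{\min(t,n-t)})$ close to the sum of the last $d-k+1$ eigenspaces, and $Df^{-n}H_k\to E_{k-1}(y)$.

Take $e^n_k$ in the line $G_k\cap Df^{-n}H_k$. This line tends to $G_k\cap E_{k-1}(y)=\R e_k$. Its $n$-th image tends to $F_k(y')\cap H_k=\R e'_k$. Its $t$-th image is $O(\theta^{\min(t,n-t)})$ close to the $k$-th eigenspace. This gives (1) and (3). The logarithm of the expansion at step $t$ differs from $\chi_k$ by a summable error, which gives (2).
\end{proof}

\medskip\noindent{\bf Chains.}
Let $z_1,\dots,z_m$ be points on distinct homoclinic orbits, with types $w_j$ and adapted bases $(v^j_i)$. Fix small disjoint balls around them. Take a passage of length $n_j$ from $z_j$ to $z_{j+1}$. For large $n_j$ it meets the balls only at its ends. Apply Lemma \ref{lines} with $e_i=v^j_{w_j^{-1}(i)}$ and $e'_i=v_i^{j+1}$. This gives $d$ numbered lines along each passage.

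Near $z_j$, the end of the incoming passage and the start of the outgoing one both tend to $z_j$. The incoming line $i$ and the outgoing line $w_j(i)$ both tend to $\R v^j_i$. So there is an affine map of determinant one, tending to the identity, which sends the first point to the second and each incoming line $i$ to the outgoing line $w_j(i)$. Realize these maps by Lemma \ref{local} in the fixed balls. As $\min n_j\to\infty$, the resulting perturbation $h$ tends to the identity in the $C^\infty$ topology.

In a \emph{closed chain} we put $z_{m+1}=z_1$ and obtain a periodic orbit of $h\circ f$. In an \emph{open chain}, the incoming data at $z_1$ are $z_1$ and its adapted lines, and the outgoing data at $z_m$ are $z_m$ and its adapted lines. We then obtain a homoclinic orbit of type $w_m\cdots w_1$.

Every permutation is a product of transpositions $s_k$. So Proposition \ref{flips} and disjoint open chains give the following.

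\begin{coro}\label{cyclic}
In Proposition \ref{flips} one can obtain instead any number of distinct homoclinic orbits of the cyclic type $i\mapsto i+1\pmod d$.
\end{coro}

\section{Rescaling}\label{rescaling}
We now prove Proposition \ref{realize}.

\subsection{The periodic orbit and its frames}
Reserve one \emph{slot} for each letter of $\Phi_\lambda$. Also reserve $6(d-1)$ slots before each letter $\sigma$, as many after it, and as many at the end of the word. By (\ref{diag}), each such group can hold any diagonal matrix of determinant one. Let $m$ be $d$ times the number of slots.

By Corollary \ref{cyclic}, we may assume that $f$ itself has $m$ distinct homoclinic orbits of cyclic type, and that the only integer relations among the $\chi_i$ are the multiples of $\sum\chi_i=0$. All constants below may depend on these orbits, but not on $n$.

Form a closed chain, and divide its passages into consecutive \emph{blocks} of $d$ passages, one block for each slot. A block is \emph{active} if its slot holds $\sigma$, and \emph{passive} otherwise. Give the passages of passive blocks the length $n$, and those of active blocks the length $n+k$, where $k=\lfloor\sqrt n\rfloor$. We get maps $g_n=h_n\circ f$, with $h_n\to\id$ in the $C^\infty$ topology, and periodic orbits $x_0,\dots,x_N=x_0$. \emph{Junction $j$} of a block, $0\le j\le d$, is the time at which $j$ of its passages have been completed.

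Put $S_i=\chi_1+\dots+\chi_i$. Since $S_d=0$, we may take $i\in\Z/d\Z$. Then
$$0=S_0<S_i<S_u\qquad\text{for } i\ne0,u .$$
At $x_0$ choose vectors $P^a_0$, $a=0,\dots,d-1$, where $P_0^a$ lies in the line number $a+1$ and has length $\varrho\,e^{nS_a}$. The scale $\varrho$ will be fixed shortly. Put $P^a_t=Dg_n^tP^a_0$, with $a$ read modulo $d$, and let $P_t$ be the matrix with these columns.

At each junction, every vector moves to the next line in the cyclic order. So in one block it experiences each exponent for the same time, and recovers its length up to a bounded factor. By Lemma \ref{lines}, at junction $j$ of an active block,
\begin{equation}\label{sizes}
\log|P^{\,i-j}_t|=\log\varrho+nS_i+k(S_i-S_{i-j})+O(1)\qquad(i\in\Z/d\Z).
\end{equation}
In a passive block the same holds with $k$ replaced by $0$. Since $k=o(n)$, at junction $j$ the vector $P^{u-j}_t$ is the longest and $P^{-j}_t$ is the shortest, each by a factor exponential in $n$.

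After the whole period, $P_N=P_0\Gamma_n$, where $\Gamma_n$ is diagonal and bounded. Its determinant is one because $g_n$ preserves $\omega$.

\subsection{Selecting one quadratic term}
The nonlinear terms will be measured by
$$\Theta_t^{a,b}=|P^a_t|^2/|P^b_t| .$$
By (\ref{sizes}), at junction $j$ of an active block the largest of these numbers is
$$\Theta_t^{u-j,-j}\asymp\varrho\,e^{2nS_u+k\tau_j},\qquad \tau_j=2(S_u-S_{u-j})+S_{-j},$$
and the others are exponentially smaller. In a passive block the term $k\tau_j$ is absent.

We have $\tau_0=\tau_d=0$ and $\tau_j>0$ for $0<j<d$. The numbers $\tau_1,\dots,\tau_{d-1}$ are distinct. Indeed, for $j\neq j'$ the difference $\tau_j-\tau_{j'}$ is an integer combination of the $S_i$, $i\in\Z/d\Z$, whose coefficients add up to zero. The coefficient of $S_{u-j}$ is $-2$ or $-3$. Hence some $S_i$ with $i\ne0$ has a nonzero coefficient, and $S_1,\dots,S_{d-1}$ are rationally independent.

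Let $\tau_{j_*}$ be the largest of them, and call junction $j_*$ of an active block \emph{critical}. Set
$$\varrho=e^{-2nS_u-k\tau_{j_*}},\qquad a_*=u-j_*,\qquad b_*=-j_* .$$
Then $\Theta^{a_*,b_*}_t\asymp1$ at critical junctions, and every other value of any $\Theta^{a,b}_t$ at a junction tends to $0$.

Along a passage, $\Theta_t^{a,b}$ is comparable to a geometric progression of ratio $e^{2\chi_i-\chi_{i'}}\neq1$, for some $i,i'$. Its sum over the passage is therefore bounded by a constant times its two end values. We conclude that
\begin{equation}\label{sums}
\sum_{t}\Theta^{a_*,b_*}_t=O(1),\qquad \sum_{t\ \rm passive}\Theta^{a_*,b_*}_t\to0,\qquad\sum_t\Theta^{a,b}_t\to0\ \text{ if }(a,b)\ne(a_*,b_*).
\end{equation}
In the same way, $\max_t\|P_t\|\to0$.

Now write $g_n$ in the moving frames:
$$G_t(\xi)=P_{t+1}^{-1}\big(g_n(x_t+P_t\xi)-x_{t+1}\big).$$
Then $G_t(0)=0$ and $DG_t(0)=\id$. All the estimates below hold on any fixed ball of the variable $\xi$. By Lemma \ref{lines}(3), row $b$ of $P^{-1}_{t+1}$ has norm comparable to $1/|P^b_t|$. Hence the component $G_t^b$ satisfies
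$$|\partial_a\partial_{a'}G_t^b|\le C\,\frac{|P_t^a|\,|P_t^{a'}|}{|P_t^b|}=C\big(\Theta_t^{a,b}\,\Theta_t^{a',b}\big)^{1/2}.$$
The derivatives of orders $3,\dots,r$ are bounded by $C\|P_t\|\max_{a,b}\Theta^{a,b}_t$. The second derivatives of the maps $g_n$ are equicontinuous, so the oscillation of $\partial_{a_*}^2G^{b_*}_t$ is $o(1)\,\Theta_t^{a_*,b_*}$.

Put $\sigma_c(\xi)=\xi+c\,\xi_{a_*}^2e_{b_*}$ and $c_t=\frac12\partial_{a_*}^2G_t^{b_*}(0)$. By (\ref{sums}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{errors}
\sum_t\|G_t-\sigma_{c_t}\|_{C^r}\to0,\qquad\sum_t|c_t|=O(1),\qquad\sum_{t\ \rm passive}|c_t|\to0 .
\end{equation}
Since $a_*\ne b_*$, the maps $\sigma_c$ form a one-parameter group. With the bounded numbers $C_t=\sum_{t'<t}c_{t'}$, we can write
$$G_t=\sigma_{C_{t+1}}\circ\widetilde G_t\circ\sigma_{C_t}^{-1},\qquad\sum_t\|\widetilde G_t-\id\|_{C^r}\to0.$$
So the composition of the $G_t$ over any interval of times is $\sigma_c+o(1)$ in the $C^r$ topology, where $c$ is the sum of the $c_t$ over that interval.

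Pass to a subsequence along which $\Gamma_n\to\Gamma$ and the sum of the $c_t$ over each active block converges. Then the composition over a passive block, or over any part of one, tends to the identity. The composition over an active block tends to some $\sigma_c$. We number the coordinates so that $\sigma_1=\sigma$.

\subsection{Inserting the letters}
To \emph{insert} a map $E$ at a junction $x_t$, where $1\le t\le N$, means to compose $g_n$ with a conservative diffeomorphism, supported in the fixed ball of that junction, which near $x_t$ has the form
$$x_t+P_t\xi\longmapsto x_t+P_tE(\xi).$$
This replaces $G_{t-1}$ by $E\circ G_{t-1}$ and leaves the other maps $G_{t'}$ unchanged. We make two kinds of insertion.

\emph{Active blocks.} Insert $\sigma_{\pm\kappa}$ at the critical junction. In the chart this is a quadratic shear with coefficient of size comparable to $\kappa/\Theta_t^{a_*,b_*}\asymp\kappa$. By Lemma \ref{local}, we can fix $\kappa>0$, independently of $n$, so small that the perturbation is as small as we wish. Choose the sign so that the limit $\sigma_c$ of the block now has $c\ne0$. Since $d\ge3$, we have $\sigma=D_c^{-1}\sigma_cD_c$, where $D_c$ is diagonal with determinant one: it multiplies $\xi_{b_*}$ by $c$, fixes $\xi_{a_*}$, and multiplies a third coordinate by $1/c$.

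\emph{Passive blocks.} Let $E$ be an elementary map which modifies the coordinate $\xi_b$. At one of the junctions $1,\dots,d$ of the block, $P^b_t$ is the shortest vector. Insert $E$ there. In the chart this is a volume preserving affine map whose distance to the identity is
$$O\Big(|P^b_t|+\max_{a\neq b}|P^b_t|/|P^a_t|\Big)\to0,$$
uniformly for bounded coefficients. The composition over the block now tends to $E$.

Fill the passive slots with the elementary letters of $\Phi_\lambda$. Use the reserved slots for $D_c$ before and $D_c^{-1}$ after each active block, and for $\Gamma^{-1}$ at the end. For large $n$, the resulting diffeomorphism $g_{n,\lambda}$ belongs to $\cV$.

Let $\Psi(\xi)=x_0+P_0\xi$. The orbit visits the ball containing $x_0$ once per period, and $\max_t\|P_t\|\to0$. So
$$R_{n,\lambda}=\Psi^{-1}\circ g_{n,\lambda}^N\circ\Psi$$
is a renormalization. It is the composition of the maps $G_t$ and the inserted maps, followed by $\Gamma_n$. Thus it is continuous in $\lambda$, it fixes the origin if the letters do, and it converges to $\Phi_\lambda$ in $C^r(B)$ uniformly in $\lambda$. This proves Proposition \ref{realize}. \qed

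\section{Appendix A: Non-conservative diffeomorphisms}
Section \ref{degenerate} also gives a $C^r$ counterpart of the theorem of \cite{BDP} on sinks and sources. The only hypothesis on the sizes of the eigenvalues concerns their product.

\begin{pro}
Let $2\le r\le\infty$, and let $f\in\diff^r(M)$ have a twisted saddle $p$ with a homoclinic tangency. If $\sum\chi_i<0$ (respectively $>0$), then $f$ is a $C^r$ limit of diffeomorphisms with arbitrarily many sinks (respectively sources). In all cases, $f$ is not $C^r$ robustly transitive.
\end{pro}
\begin{proof}
Take many homoclinic orbits of cyclic type, by Corollary \ref{cyclic}. Close each of them on itself by a chain with one passage of length $n$. The derivative of the return map permutes $d$ independent lines cyclically, so its $d$-th power is a multiple of the identity. The modulus of its determinant is comparable to $e^{n\sum\chi_i}$. For large $n$ the orbit is therefore a sink or a source. If $\sum\chi_i=0$, first change the Jacobian at $p$ slightly and restore the tangency.
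\end{proof}

In both settings, the following question separates these criteria from a complete $C^r$ dichotomy for homoclinic classes.

\begin{que}
Suppose that a homoclinic class of a $C^r$ diffeomorphism has no dominated splitting. Can a $C^r$ small perturbation create a twisted saddle with a homoclinic tangency?
\end{que}

\begin{thebibliography}{ACW2}
\bibitem[An]{An} E. Anders\'en, Volume-preserving automorphisms of $\mathbb C^n$, \emph{Complex Variables} 14 (1990).
\bibitem[AM]{AM} A. Arbieto and C. Matheus, A pasting lemma and some applications for conservative systems, \emph{Ergodic Theory Dynam. Systems} 27 (2007).
\bibitem[Av]{Av} A. Avila, On the regularization of conservative maps, \emph{Acta Math.} 205 (2010).
\bibitem[ACW1]{ACW1} A. Avila, S. Crovisier and A. Wilkinson, Diffeomorphisms with positive metric entropy, \emph{Publ. Math. IH\'ES} 124 (2016); arXiv:1408.4252.
\bibitem[ACW2]{ACW2} A. Avila, S. Crovisier and A. Wilkinson, $C^1$ density of stable ergodicity, \emph{Adv. Math.} 379 (2021).
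\bibitem[BR]{BR} P. Barrientos and A. Raibekas, Robust tangencies of large codimension, \emph{Nonlinearity} 30 (2017).
\bibitem[BT]{BT} P. Berger and D. Turaev, On Herman's positive entropy conjecture, \emph{Adv. Math.} 349 (2019).
\bibitem[BC]{BC} C. Bonatti and S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, \emph{Invent. Math.} 158 (2004).
\bibitem[BD1]{BD1} C. Bonatti and L. J. D\'{\i}az, On maximal transitive sets of generic diffeomorphisms, \emph{Publ. Math. IH\'ES} 96 (2002).
\bibitem[BD2]{BD2} C. Bonatti and L. J. D\'{\i}az, Abundance of $C^1$-robust homoclinic tangencies, \emph{Trans. Amer. Math. Soc.} 364 (2012).
\bibitem[BDP]{BDP} C. Bonatti, L. J. D\'{\i}az and E. Pujals, A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources, \emph{Ann. of Math.} 158 (2003).
\bibitem[BV]{BV} C. Bonatti and M. Viana, Lyapunov exponents with multiplicity 1 for deterministic products of matrices, \emph{Ergodic Theory Dynam. Systems} 24 (2004).
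\bibitem[CS]{CS} C.-Q. Cheng and Y.-S. Sun, Existence of invariant tori in three-dimensional measure-preserving mappings, \emph{Celestial Mech. Dynam. Astronom.} 47 (1990).
\bibitem[vdE]{vdE} A. van den Essen, \emph{Polynomial Automorphisms and the Jacobian Conjecture}, Birkh\"auser, 2000.
\bibitem[GST]{GST} S. Gonchenko, L. Shilnikov and D. Turaev, On dynamical properties of multidimensional diffeomorphisms from Newhouse regions I, \emph{Nonlinearity} 21 (2008).
\bibitem[GTS]{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, \emph{Nonlinearity} 20 (2007).
\bibitem[K]{K} A. Katok, Bernoulli diffeomorphisms on surfaces, \emph{Ann. of Math.} 110 (1979).
\bibitem[MT]{MT} D. Mints and D. Turaev, High order tangencies, paratangencies, and universal dynamics, arXiv:2611.29561.
\bibitem[N]{N} S. Newhouse, Quasi-elliptic periodic points in conservative dynamical systems, \emph{Amer. J. Math.} 99 (1977).
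\bibitem[PS]{PS} C. Pugh and M. Shub, Stable ergodicity and julienne quasi-conformality, \emph{J. Eur. Math. Soc.} 2 (2000).
\bibitem[SX]{SX} R. Saghin and Z. Xia, Partial hyperbolicity or dense elliptic periodic points for $C^1$-generic symplectic diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 358 (2006).
\bibitem[Ta]{Ta} A. Tahzibi, Stably ergodic diffeomorphisms which are not partially hyperbolic, \emph{Israel J. Math.} 142 (2004); questions numbered as in the 2002 preprint.
\bibitem[Tu1]{Tu1} D. Turaev, Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps, \emph{Nonlinearity} 16 (2003).
\bibitem[Tu2]{Tu2} D. Turaev, Maps close to identity and universal maps in the Newhouse domain, \emph{Comm. Math. Phys.} 335 (2015).
\bibitem[X]{X} Z. Xia, Existence of invariant tori in volume-preserving diffeomorphisms, \emph{Ergodic Theory Dynam. Systems} 12 (1992).
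\bibitem[Y]{Y} J.-C. Yoccoz, Travaux de Herman sur les tores invariants, S\'eminaire Bourbaki, \emph{Ast\'erisque} 206 (1992).
\end{thebibliography}
\end{document}
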